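\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\ind}{\mathbf 1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\gep}{\varepsilon}
\newcommand{\tf}{\textsc{f}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\title[Universality for stretched exponential pinning]{A universal critical exponent for disordered pinning with stretched exponential tails}
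\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quenched disorder can turn a first-order phase transition into a continuous one. For the pinning of a renewal process with inter-arrival law $K(n)\asymp\exp(-Jn^\zeta)$, Lacoin showed that this happens when $\zeta\le 1/2$. He gave two different bounds on the critical exponent of the free energy, whose existence was left open. We prove that for $\zeta$ in an interval $(\zeta_0,1/2)$ the free energy is asymptotic to $C(h-h_c)^\nu$, where $\nu$ depends on $\zeta$ only. The exponent is the same for every disorder strength, every log-convex $K$ and every log-concave disorder law with all exponential moments. At the critical point we find the asymptotic mean number of contacts, and we show that the rescaled log-partition function converges to a universal non-Gaussian self-similar field.\\
{\it Keywords: Disordered pinning, Rounding effect, Critical exponent, Universality, Renormalization.}
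\end{abstract}

\maketitle

\section{Introduction}

Imry and Ma \cite{IM} observed that a first-order transition should not survive the addition of disorder if the fluctuations of the energy inside a large droplet exceed the cost of creating it. This rounding effect is now a theorem in many settings, among them planar spin systems \cite{AW} and pinning models \cite{GT}. The proofs yield inequalities. They do not describe the critical point that replaces the discontinuity. In particular, they do not say whether it has critical exponents, or whether these depend on the disorder.

We answer these two questions for the pinning model with stretched exponential tails studied by Lacoin \cite{La}, in a range of parameters adjacent to the threshold where rounding sets in. The disorder has a fixed and arbitrary strength.

\subsection{The disordered pinning model}

Let $\tau$ be a renewal process with law $\bP$, started at $0$, whose increments have distribution $K$ on $\bbN=\{1,2,\dots\}$. Let $(\omega_x)_{x\in\bbZ}$ be IID centered variables with unit variance and law $\bbP$. For $\beta>0$, $h\in\mathbb R$ and integers $a\le b$, set
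\[
Z^{\beta,h,\omega}_{a,b}:=\bE\Big[e^{\sum_{n=1}^{b-a}(\beta\omega_{a+n}+h)\ind_{\{n\in\tau\}}}\ind_{\{b-a\in\tau\}}\Big].
\]
We write $\bE_N^{\beta,h,\omega}$ for expectation under the Gibbs measure with partition function $Z^{\beta,h,\omega}_{0,N}$. The free energy and the critical point are
\[
\tf(\beta,h):=\lim_{N\to\infty}\frac1N\bbE\log Z^{\beta,h,\omega}_{0,N},\qquad h_c(\beta):=\sup\{h:\tf(\beta,h)=0\}.
\]
We refer to \cite{Gi} for background. The question considered here is whether
\begin{equation}\label{nu}
\tf(\beta,h_c(\beta)+u)\approx u^\nu\qquad\text{as }u\searrow0
\end{equation}
for some $\nu$, and on what $\nu$ depends.

\subsection{Disorder relevance and the critical exponent}

Suppose first that $K(n)\sim cn^{-1-\alpha}$. For $\alpha<1/2$ and small $\beta$, the exponent is that of the pure model \cite{Al}. For every $\alpha$ and $\beta>0$ the free energy vanishes at least quadratically \cite{GT,GZ}, so that disorder changes the critical behavior when $\alpha>1/2$. An essential singularity is predicted in that case \cite{DR}, and has been proved for a toy model \cite{CDDHLS}. For $\alpha\in(1/2,1)$, universal limits have been constructed when $\beta$ tends to zero \cite{CSZ,CTT}. They describe the crossover from pure to disordered behavior, and leave \eqref{nu} open.

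Suppose now that $K(n)\sim c\exp(-n^\zeta)$ with $\zeta\in(0,1)$. The pure model then has a first-order transition. Under suitable assumptions on $K$ and $\omega$, it is shown in \cite{La} that the transition stays of first order if $\zeta>1/2$ and is rounded if $\zeta\le1/2$. For $\zeta<1/2$ and Gaussian disorder, the bounds obtained there are
\begin{equation}\label{lac}
c\,(u/|\log u|)^{(1-\zeta)/\zeta}\le \tf(\beta,h_c(\beta)+u)\le C u^{2(1-\zeta)} .
\end{equation}
The rounded transition thus has finite order, but \eqref{lac} does not decide whether $\nu$ exists.

\section{Presentation of the results}

\subsection{Results}

\begin{assumption}\label{ass}
The sequence $K$ is log-convex, and $\log K(n)=-Jn^\zeta+O(1)$ for some $J>0$. The variable $\omega_1$ has a log-concave density and finite exponential moments of all orders.
\end{assumption}

The basic example is $K(n)\propto\exp(-n^\zeta)$ with Gaussian or uniform disorder.

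\begin{theorem}\label{thm1}
There exist $\zeta_0<1/2$ and a function $\nu:(\zeta_0,1/2)\to(1,\infty)$ with the following property. Let $\zeta\in(\zeta_0,1/2)$ and let Assumption~\ref{ass} hold. Then for every $\beta>0$ there is $C\in(0,\infty)$ such that
\[
\tf(\beta,h_c(\beta)+u)=(C+o(1))\,u^{\nu(\zeta)}\qquad\text{as }u\searrow0 .
\]
Moreover $2(1-\zeta)\le\nu(\zeta)\le(1-\zeta)/\zeta$.
\end{theorem}

Only the amplitude $C$ depends on $\beta$, $K$ and the law of $\omega$. The next result gives the size of the critical contact set, together with the scaling relation that ties it to $\nu$.

\begin{theorem}\label{thm2}
Under the hypotheses of Theorem~\ref{thm1}, there is $C'\in(0,\infty)$ such that, as $N\to\infty$,
\[
\bbE\,\bE_N^{\beta,h_c(\beta),\omega}\big[\#(\tau\cap[1,N])\big]=(C'+o(1))N^{d},\qquad d=\zeta+\frac{1-\zeta}{\nu(\zeta)} .
\]
\end{theorem}

The last result identifies the critical point itself as a universal object.

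\begin{theorem}\label{thm3}
For $\zeta\in(\zeta_0,1/2)$ there is a random field $(\cX(s,t))_{0\le s\le t}$, whose law depends on $\zeta$ only, such that under the hypotheses of Theorem~\ref{thm1}
\[
\frac1{JN^\zeta}\log Z^{\beta,h_c(\beta),\omega}_{\lfloor Ns\rfloor,\lfloor Nt\rfloor}\ \Longrightarrow\ \cX(s,t)
\]
in the sense of finite-dimensional distributions, with convergence of all moments. The field is stationary and self-similar with index $\zeta$, and its values on non-overlapping intervals are independent. The variable $\cX(0,1)$ is at least $-1$ and is not constant. In particular it is not Gaussian.
\end{theorem}

\begin{remark}
We do not treat the whole range $\zeta\in(0,1/2)$. The proof is perturbative in $1/2-\zeta$, and it gives neither a numerical value of $\zeta_0$ nor a formula for $\nu(\zeta)$. It is not perturbative in $\beta$, and $\zeta_0$ is an absolute constant.
\end{remark}

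\subsection{Why the strength of the disorder is forgotten}

Put $\gep:=1/2-\zeta$. We first show that the critical log-partition function on a length $R$ is close to the increment of a Brownian motion, with a standard deviation $\sigma(R)$ that is a small multiple of $R^\zeta$. A jump of length $R$ is therefore favorable only where this Brownian motion drops by many standard deviations.

Next we follow a perturbation of the model through the scales. Up to terms that decay quickly, it acts on the next scale through two numbers: a change of mean and a change of variance. The first is removed by adjusting $h$. The second is marginal at $\zeta=1/2$, and the main point is to prove that it decays when $\zeta<1/2$.

We do not compute its rate of decay, which would require sharp estimates on rare events. We use instead an exact identity, \eqref{euler} below. It says that the energy collected in windows of length $2R$ differs from that collected in windows of length $R$ by the cost of the jumps between them, up to a small entropy term. Each such jump is a large deviation, so it damps the perturbation by a large multiple of its probability. On the other hand, jumps must remove on average a fraction of order at least $\gep$ of the contacts at each scale. The rate of decay is thus a large multiple of $\gep$.

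Finally we interpolate between any two models, and between a model and a copy of itself on a coarser lattice. The first interpolation gives universality, and the second gives exact power laws.

\subsection{Comparison with other approaches}

The underlying picture is that of a zero-temperature fixed point close to the lower critical dimension, proposed for the random field Ising model by Bray and Moore \cite{BM}. For pinning of the lattice free field in dimension three and higher, the quenched exponent is known for a different reason: the quenched and annealed critical points coincide \cite{GL}. Stretched exponential pinning with heavy-tailed disorder has a scaling limit of another kind \cite{To}.

Several of our tools are borrowed. The use of the FKG inequality in this model and the bound \eqref{finvol} come from \cite{La}. The lower bound on the variance in Lemma~\ref{infl} is of the type used in \cite{AW,CCFS}. Step~2 of Section~\ref{secbrown} uses the fractional moment method of \cite{DGLT}. The idea that a good annulus screens what lies inside it is familiar from percolation \cite{Ke,GPS}, and the two norms of Section~\ref{secstep} play the same roles as in a Lasota--Yorke inequality.

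\section{Preliminaries}

\subsection{Notation}

The interpolations require a slightly larger class of systems. A \emph{model} is given by a period $m\in\bbN$, a number $J>0$, a kernel $K(a,b)=K(a+m,b+m)>0$ defined for integers $a<b$, and a potential
\[
V_x=h+\Psi(\xi_x).
\]
Here $\Psi$ is convex, and the $\xi_x$ are IID vectors with a log-concave density. We require that
\begin{equation}\label{monge}
K(a,d)K(b,c)\ge K(a,c)K(b,d)\qquad\text{for }a\le b<c\le d,
\end{equation}
and that, for some constant $\Gamma$,
\begin{gather*}
m\le\Gamma,\qquad \Gamma^{-1}\le J\le\Gamma,\qquad |\log K(a,b)+J(b-a)^\zeta|\le\Gamma,\\
\bbE e^{2|\Psi(\xi_1)|}\le\Gamma,\qquad \Var\Psi(\xi_1)\ge\Gamma^{-1}.
\end{gather*}
Assumption~\ref{ass} gives a model of period one, with $V_x=h+\beta\omega_x$.

Throughout, $\gep=1/2-\zeta>0$ is smaller than an absolute constant. The letters $c,C$ denote absolute constants, whereas $c_*,C_*$ may depend on $\zeta$ and $\Gamma$. A length is \emph{large} if it exceeds some $C_*$. Until the end of Section~\ref{secirr}, \emph{$o(1)$ denotes a quantity which, once the lengths involved are large, is bounded by a function of $\gep$ alone that tends to $0$ with $\gep$.} Auxiliary parameters such as $k,\lambda,L$ are fixed before $\gep$. All estimates are uniform over models with a given $\Gamma$.

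For an interval $I=[a,b]$ let
\[
Z(I)=Z(a,b):=\sum_{a=\tau_0<\dots<\tau_n=b}\ \prod_{i=1}^nK(\tau_{i-1},\tau_i)e^{V_{\tau_i}},\qquad X:=J^{-1}\log Z,
\]
with $Z(a,a)=1$. Let $\bP_I$ be the corresponding Gibbs measure on contact sets $\tau\ni a,b$, and $\langle\cdot\rangle_I$ its expectation. For $a<b$, $E_{a,b}$ is the event that $(a,b)$ is a \emph{jump}, that is, $a$ and $b$ are consecutive contacts. We also put $E_{a,a}:=\{a\in\tau\}$, and
\[
Y(I):=\max_{s\le t\in I}|X(s,t)|,\qquad Y^+(I):=\max_{s\le t\in I}X(s,t),\qquad Y(R):=Y([0,R]).
\]
Finally $I_R:=[-R,R]$, $\cD:=\{m2^n:n\ge0\}$, and $\|T\|_\psi:=\inf\{t>0:\bbE e^{|T|/t}\le2\}$.

\subsection{Finite volume bounds}

For $a\le s\le b$ we have
\begin{gather}
X(a,s)+X(s,b)\le X(a,b)\le\max_{a\le u\le s}X(a,u)+\max_{s\le t\le b}X(t,b)+C_*\log(b-a+2),\label{add}\\
X(a,b)\ge-(b-a)^\zeta-C_*(1+|V_b|).\label{low}
\end{gather}
For the upper bound in \eqref{add}, sum over the jump $(u,t+1)$ with $u\le s\le t$, and use $K(u,t+1)\le C_*K(t,t+1)$. It follows that $Y$ and $Y^+$ are subadditive, up to a term $C_*\log(\text{length})$. Also, for $[s,t]\subset[a,b]$,
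\begin{equation}\label{inside}
X(s,t)\le X(a,b)+(s-a)^\zeta+(b-t)^\zeta+C_*\big(1+\max_{a<x\le b}|V_x|\big).
\end{equation}
Since $V_b\le JY([a,b])+C_*$, every interval $H\supset[a,b]$ satisfies
\begin{equation}\label{nojump}
\bP_H(E_{a,b})\le \frac{K(a,b)e^{V_b}}{Z(a,b)}\le C_*\exp\big(2JY([a,b])-J(b-a)^\zeta\big).
\end{equation}

Let $N\in m\bbN$. Inserting a contact at $N$ gives
\[
X(0,2N)\le X(0,N)+X(N,2N)+2N^\zeta+C_*(1+|V_N|).
\]
Iterating this and using superadditivity, as in \cite{La}, we get
\begin{equation}\label{finvol}
0\le J^{-1}\tf(h)-N^{-1}\bbE X(0,N)\le C_*N^{\zeta-1}.
\end{equation}
We define $h_N>h_c$ by
\[
\bbE X(0,N)=N^\zeta\qquad\text{at }h=h_N .
\]
The annealed bound and the configuration with all contacts show that $|h_c|,|h_N|\le C_*$. We only consider $|h|\le C_*$.

\begin{lemma}\label{mom}
For $R\in\cD$ put
\[
A(R):=R^{1/3}+\max_{r\in\cD,\,r\le R}(R/r)^{1/4}\,\bbE Y(r).
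\]
Then $\|Y(R)\|_\psi\le CA(R)$ for large $R$. The same holds with $Y^+$ in place of $Y$.
\end{lemma}

\begin{proof}
Let $T\ge0$ and $t=\|T\|_\psi$. For $\lambda\le1/(4t)$, the Cauchy--Schwarz inequality gives
\[
\bbE e^{\lambda T}\le1+\lambda\bbE[Te^{\lambda T}]\le1+C\lambda\sqrt{t\,\bbE T}.
\]
Hence a sum of $k$ independent copies of $T$ has norm at most $C_0(t+k^2\bbE T)$, with $C_0$ absolute. Fix a power of two $k$ with $k^{1/4}\ge2C_0$. Since $A(kR)\ge k^{1/4}A(R)$, subadditivity gives, for large $R$,
\[
\frac{\|Y(kR)\|_\psi}{A(kR)}\le\frac12\,\frac{\|Y(R)\|_\psi}{A(R)}+C .
\]
The lemma follows by iteration.
\end{proof}

\subsection{Consequences of the FKG inequality}

By \eqref{monge}, the conditional probability that $x\in\tau$ given all other sites is an increasing function of the other contacts and of $V$. The theorems of \cite{FKG,Ho} then say that $\bP_I$ is positively associated, that it is stochastically increasing in $V$, and that its conditional laws are stochastically increasing in the conditioning. In particular
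\[
\bP_H(E_{a,b})=\bP_H(a,b\in\tau)\,\bP_{[a,b]}(E_{a,b})
\]
is nonincreasing in $H\supset[a,b]$ and nondecreasing in $V_x$ for $x\notin(a,b)$. We also use Harris's inequality: nondecreasing functions of $V$ are positively correlated.

\begin{lemma}\label{couple}
\textup{(i)} For $a\le a'<b'\le b$,
\[
1\le\frac{Z(a,b)Z(a',b')}{Z(a,b')Z(a',b)}\le\frac1{\bP_{[a,b]}(\tau\cap[a',b']\ne\emptyset)}.
\]
\textup{(ii)} Let $a<s\le t<b$ and $H\supset[a,b]$. The laws of $\tau\cap[s,t]$ under $\bP_H$ and $\bP_{[a,b]}$ are at total variation distance at most $\bP_H(\tau\text{ misses }[a,s)\text{ or }(t,b])$.
\end{lemma}

\begin{proof}
The ratio in (i) equals $\bP_{[a',b]}(b'\in\tau)/\bP_{[a,b]}(b'\in\tau)$. The lower bound is monotonicity. For the upper bound, condition on the first contact in $[a',b']$ and use monotonicity again.

For (ii), couple $\tau\sim\bP_H$ and $\tau'\sim\bP_H(\,\cdot\mid a,b\in\tau)$ one site at a time, keeping $\tau\subset\tau'$ on the revealed sites. Reveal $a,a+1,\dots$ up to the first contact of $\tau$, and then do the same with $b,b-1,\dots$. If both contacts are found outside $[s,t]$, the two conditional laws between them coincide.
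\end{proof}

\begin{lemma}\label{infl}
Let $t(n):=\sum_{x=1}^n\bbE\bP_{[0,n]}(x\in\tau)=J\partial_h\bbE X(0,n)$. Then
\[
c_*\Var X(0,n)\le t(n)\le C_*\sqrt{n\Var X(0,n)},\qquad 0\le\partial_ht(n)\le C_*n^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $f$ be a function of $V_1,\dots,V_n$ with $|\partial_x^2f|\le\partial_xf$ for all $x$. Then $\partial_xf$ is within a factor $e^{|V_x|}$ of its value at $V_x=0$. Integrating first over $V_x$, we get $\operatorname{Cov}(f,V_x)\ge c_*\bbE\partial_xf$, and so
\[
\sum_x\bbE\partial_xf\le C_*\sqrt{n\Var f}.
\]
In the same way the Efron--Stein inequality gives $\Var f\le C_*\sum_x\bbE(\partial_xf)^2$. Apply this to $f=\log Z(0,n)$, for which $\partial_xf=p_x:=\bP_{[0,n]}(x\in\tau)$. Then apply it to $f=\sum_yp_y\le n$. In that case $\partial_xf$ is $p_x(1-p_x)$ times a factor which does not depend on $V_x$, and which is nonnegative by FKG.
\end{proof}

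The next lemma bounds the probability that a contact or a jump survives when the interval is enlarged. For $a\le b$ put
\[
f_r=f_r(a,b):=\bP_{[a-r,b+r]}(E_{a,b}).
\]
Let $\mathcal A_r(\kappa)$ be the event that
\[
X(s,a)\ge\kappa\ \text{ for all }s\in[a-2r,a-r),\qquad X(b,t)+\frac{V_b-V_t}J\ge\kappa\ \text{ for all }t\in(b+r,b+2r].
\]

\begin{lemma}\label{extend}
For large $r$ we have $\bbE f_{2r}\ge(1-1/r)\,\bbP(\mathcal A_r(\kappa))\,\bbE f_r$ with $\kappa=r^{1/4}$. If $r\ge b-a$, this also holds with $\kappa=-r^\zeta/10$.
\end{lemma}

\begin{proof}
Work under $\bP_{[a-2r,b+2r]}$, on $\mathcal A_r(\kappa)$. If $\tau$ misses $[b,b+r]$, it has a jump $(s,t)$ with $s<b$ and $t>b+r$. Replace this jump by the jump $(s,b)$ followed by an arbitrary path from $b$ to $t$. The weight is multiplied by at least
\[
c_*\exp J\big(\kappa+(t-s)^\zeta-(b-s)^\zeta\big).
\]
If $r\ge b-a$, then $(t-s)^\zeta-(b-s)^\zeta\ge(4^\zeta-3^\zeta)r^\zeta\ge r^\zeta/6$. Sum over $t$, and argue in the same way on the left. In both cases $\tau$ meets $[a-r,a]$ and $[b,b+r]$ with probability at least $1-1/r$.

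Conditioning on the outermost contacts in these two intervals gives $f_{2r}\ge(1-1/r)f_r\ind_{\mathcal A_r(\kappa)}$. Given the potential on $(a,b)$, both $f_r$ and $\ind_{\mathcal A_r(\kappa)}$ are nondecreasing in $V$, and the latter does not depend on the potential on $(a,b)$. Harris's inequality concludes the proof.
\end{proof}

\section{The critical system is almost Brownian}\label{secbrown}

From now on, $\sigma(R)^2$ denotes the variance of $X(0,R)$ \emph{at $h=h_c$}.

\begin{proposition}\label{brown}
Let $R\in\cD$ be large. Then
\begin{itemize}
\item[(a)] $c\gep R^\zeta\le\sigma(R)\le o(1)R^\zeta$ and $\sigma(2R)=(\sqrt2+o(1))\sigma(R)$.
\end{itemize}
Suppose moreover that $h=h_c$, or that $h=h_N$ and $R\le\gep^3N$. Then
\begin{itemize}
\item[(b)] $\|Y(R)\|_\psi\le C\sigma(R)$;
\item[(c)] $V$ can be coupled with a Brownian motion $B$ so that, with probability $1-o(1)$,
\[
\max_{0\le a\le b\le R}\big|X(a,b)/\sigma(R)-(B_{b/R}-B_{a/R})\big|=o(1).
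\]
\end{itemize}
\end{proposition}

\subsection{Proof of Proposition \ref{brown}}

We take $h=h_c$ until Step~6, so that $\mu(R):=\bbE X(0,R)\le0$ by \eqref{finvol}. Then $\bbE X(0,R)_+\le R^\zeta+C_*$ by \eqref{low}. Hence \eqref{inside} and Lemma~\ref{mom} give
\[
\|Y(R)\|_\psi\le CR^\zeta .
\]
For an integer $k$, cut $[0,kR]$ into $k$ blocks of length $R$. Let $X_i$ and $Y_i$ be the values of $X$ and $Y$ on the $i$-th block, and put
\[
S_t:=\sum_{i\le t/R}X_i,\qquad D:=X(0,kR)-S_{kR}\ge0.
\]
Superadditivity gives, for $0\le a\le b\le kR$,
\begin{equation}\label{walk}
-3\max_iY_i\le X(a,b)-(S_b-S_a)\le D+3\max_iY_i .
\end{equation}

\medskip\noindent\emph{Step 1: $\sigma(R)=o(R^\zeta)$.}
The quantity $e^{-JD}$ is the probability that $\tau$ contains all the endpoints of the blocks. So $D$ is nonincreasing in $V$, while $X(0,kR)$ is nondecreasing. By Harris's inequality,
\begin{equation}\label{vardec}
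\sigma(kR)^2+\Var D\le k\sigma(R)^2 .
\end{equation}
Let $q(R):=\sigma(R)^2R^{-2\zeta}\le C$ and $\delta>0$. We claim that for a suitable power of two $k=k(\delta)$, small $\gep$ and large $R$,
\[
q(kR)\le\max(\delta,\ q(R)-1/k).
\]
Take $\gep$ so small that $k^{2\gep}q(R)\le q(R)+1/k$. If the claim fails, \eqref{vardec} gives $\Var D\le2k^{-1}(kR)^{2\zeta}$ and $q(R)\ge\delta-1/k$. When $k$ is large enough, the Berry--Esseen theorem shows that $(X(0,kR)-\mu(kR))/(kR)^\zeta$ is close in law to a centered Gaussian of variance at least $\delta/2$. It is then below $-2$ with a probability bounded away from zero. Since $\mu\le0$, this contradicts \eqref{low}. Iterating the claim gives $q(R)\le\delta$ for large $R$.

\medskip\noindent\emph{Step 2: $A(R)=o(R^\zeta)$.}
If $a,b\in[0,kR]$ are multiples of $R$, then $\bbE X(a,b)_+\le\sqrt k\,\sigma(R)$ by \eqref{vardec}. Any other $X(a,b)$ exceeds one of these by at most $2\max_iY_i$. Therefore
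\[
\bbE Y^+(kR)\le k^{5/2}\sigma(R)+CR^\zeta\log k .
\]
As $k$ is arbitrary, Lemma~\ref{mom} gives $\|Y^+(R)\|_\psi=o(R^\zeta)$.

We next show that $\mu(R)=o(R^\zeta)$. Suppose that $\mu(R)\le-\delta R^\zeta$ for a fixed $\delta>0$, and put
\[
\Lambda:=\max_{0<a\le b\le R}\Big(V_a/J+X(a,b)-\tfrac13\big(a^\zeta+(R-b)^\zeta\big)\Big).
\]
Use \eqref{inside} and Step~1 when $a^\zeta+(R-b)^\zeta\le\delta R^\zeta/2$, and the bound on $Y^+$ otherwise. This shows that $\Lambda\le-\delta R^\zeta/7$ with probability $1-o(1)$. Also $\|\Lambda_+\|_\psi=o(R^\zeta)$. Hence, for a suitably large $\lambda=\lambda(\delta)$ and small $\gep$,
\begin{equation}\label{frac}
\bbE\big[e^{\lambda\Lambda/R^\zeta}\big]\sum_{n\ge0}e^{-\lambda n^\zeta/3}\le\frac12 .
\end{equation}

Decompose $Z(0,nR)$ according to the set of visited blocks and the first and last contact in each. Since $(x+y+w)^\zeta\ge(x^\zeta+y^\zeta+w^\zeta)/3$, each visited block contributes at most $C_*R^2$ times an independent copy of $e^{J\Lambda}$. Each run of $l$ skipped blocks contributes at most $e^{-J(lR)^\zeta/3}$. With $\gamma:=\lambda/(JR^\zeta)\le1$, we get
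\[
\bbE\big[Z(0,nR)^\gamma\big]\le\sum_{i\ge1}\big((C_*R^2)^\gamma\cdot\text{left side of \eqref{frac}}\big)^i .
\]
For large $R$ the ratio of this series is less than one. By continuity it remains so for $h$ slightly above $h_c$. Then $\tf(h)=0$ for such $h$, a contradiction.

The lower bound in \eqref{walk}, with $k$ arbitrary, now gives $\bbE Y(R)=o(R^\zeta)$.

\medskip\noindent\emph{Step 3: the defect of additivity.}
Let $s$ be an endpoint of a block. Summing over the jump that covers $s$, we get
\[
\frac1{\bP_{[0,kR]}(s\in\tau)}\le1+\sum_{0\le u<s<t\le kR}\frac{K(u,t)e^{V_t}}{Z(u,s)Z(s,t)} .
\]
If $r/2<t-u\le r$, the summand is at most $C_*\exp J\big(3Y([s-r,s+r])-(r/2)^\zeta\big)$. By FKG, $JD$ is at most the sum over $s$ of the logarithm of the left side. Using $(x-t)_+\le x^2/t$, Lemma~\ref{mom} and $A(2r)\le CA(r)$, we obtain for a fixed power of two $k$
\begin{equation}\label{defect}
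\|D\|_{L^2}\le C_*\log R+C_k\sum_{r\in\cD,\,r\le R}A(r)^2r^{-\zeta}=o(A(R)).
\end{equation}
The last equality uses Step~2 and $A(r)\le(r/R)^{1/4}A(R)$.

\medskip\noindent\emph{Step 4: $\sigma(R)\ge R^{0.49}$.}
Put $\pi(R):=\bbE\bP_{I_R}(0\in\tau)$. Lemma~\ref{extend} and Step~2 give $\pi(2R)\ge(1-o(1))\pi(R)$. By monotonicity $t(R)\ge R\pi(R)/m$, so Lemma~\ref{infl} yields
\begin{equation}\label{ccfs}
\pi(R)\le C_*\sqrt{R^{-1}\Var X(0,R)} .
\end{equation}
This proves the claim. Note that \eqref{ccfs} holds for every $h$.

\medskip\noindent\emph{Step 5: $\mu(R)=o(A(R))$ and $A(R)\le C\sigma(R)$.}
By \eqref{walk} and \eqref{defect},
\[
\bbE Y(kR)\le2k|\mu(R)|+4\sqrt k\,\sigma(R)+CA(R)\log k.
\]
Also $A(kR)\le k^{1/3}A(R)+k^{1/4}\bbE Y(kR)$. So for a sufficiently large absolute power of two $k$,
\begin{equation}\label{Arec}
A(kR)\le k^{0.4}A(R)+C_k(|\mu(R)|+\sigma(R)).
\end{equation}
Let $w:=\sup_nk^{-0.9n}A(k^nR)$, which is finite. We have $\mu(kR)=k\mu(R)+\bbE D$ and $\mu(R)/R\to0$, and hence $|\mu(k^nR)|\le o(1)k^{0.9n}w$. By \eqref{vardec}, $\sigma(k^nR)\le Ck^{n/2}A(R)$. Inserting these bounds in \eqref{Arec} gives $w\le w/2+C_kA(R)$. Thus $\mu(R)=o(A(R))$, and
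\[
A(kR)\le k^{0.45}A(R)+C_k\sigma(R),\qquad\sigma(kR)\ge\sqrt k\,\sigma(R)-o(A(R)).
\]
For a large absolute $Q$, the inequality $A\le Q\sigma$ passes from $R$ to $kR$. As long as it fails, $A(kR)\le k^{0.46}A(R)$. By Step~4 this cannot go on beyond a length $C_*$.

\medskip\noindent\emph{Step 6: conclusion.}
Step~5 and Lemma~\ref{mom} give (b), and \eqref{defect} gives $\sigma(2R)=(\sqrt2+o(1))\sigma(R)$. Statement (c) follows from \eqref{walk} and Donsker's theorem for triangular arrays, on cutting $[0,R]$ into a large fixed number of blocks.

For $k=2$, the sum in \eqref{defect} is now at most $C_*+C\sigma(R)^2R^{-\zeta}$. So $x(R):=\sigma(R)R^{-\zeta}$ satisfies
\[
x(2R)\ge2^\gep x(R)\big(1-Cx(R)-\gep/10\big).
\]
Thus $x$ grows geometrically while it is below $c\gep$, and it never drops by more than a factor two. This completes the proof of (a).

Finally, let primes refer to $h=h_N$, and let $R\le\gep^3N$. Superadditivity and \eqref{low} give
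\[
\bbE X'(0,R)\le CRN^{\zeta-1}\le C\gep^{3/2}R^\zeta=o(\sigma(R)).
\]
Hence $X'(0,R)-X(0,R)$ is nonnegative with mean $o(\sigma(R))$. Moreover
\[
X(a,b)\le X'(a,b)\le X'(0,R)-X(0,a)-X(b,R).
\]
This transfers (c) to $X'$, and shows that $\bbE Y'(R)\le C\sigma(R)$. Lemma~\ref{mom} then gives (b). \qed

\medskip
For $n\in m\bbN$ and $R\in\cD\cap[n,2n)$, monotonicity gives $t(R)\le2t(n)$. Since $t(n)$ increases with $h$, Lemma~\ref{infl} and Proposition~\ref{brown} imply
\begin{equation}\label{tbounds}
t(n)\ge c_*n^{2\zeta}\quad\text{for }h\ge h_c,\qquad t(n)\le C_*n^{1/2+\zeta}\quad\text{for }h=h_c .
\end{equation}

\subsection{The environment around a contact or a jump}

Until the end of Section~\ref{secirr}, $h=h_N$ and all scales in $\cD$ that we use are at most $\gep^3N$. Lemma~\ref{extend} and Proposition~\ref{brown} show that, for large $r\in\cD$,
\begin{equation}\label{double}
\bbE f_{2r}\ge c\,\bbE f_r,\qquad\text{and}\qquad \bbE f_{2r}\ge(1-o(1))\bbE f_r\ \text{ if }r\ge b-a .
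\end{equation}
We deduce that a contact or a jump, however unlikely, does not distort the environment on either side of it.

\begin{lemma}\label{palm}
Let $R\in\cD$ be large, $-R/2\le a\le b\le R/2$ and $\chi:=\bP_{I_R}(E_{a,b})$. For each fixed $q\ge1$,
\[
\bbE\big[\chi\,\big(Y([-R,a])+Y([b,R])\big)^q\big]\le C_q\,\sigma(R)^q\,\bbE\chi+R^{-20}.
\]
\end{lemma}

\begin{proof}
By H\"older's inequality it suffices to consider large $q$. We have $f_{2R}\le\chi\le f_{R/2}$. Cover $[b,R]$ by $[b,b+r_0]$, where $r_0=C_*$, and by the intervals $[b+r,b+2r]$ with $r=2^{-n}R\ge r_0$. The variable $Y([b+r,b+2r])$ is independent of $f_{\min(r,R/2)}\ge\chi$. By \eqref{double} and Proposition~\ref{brown},
\[
\bbE\big[\chi\,Y([b+r,b+2r])^q\big]\le C_q\,2^{-0.4nq}\sigma(R)^q\,C^{n+2}\,\bbE\chi .
\]
The $q$-th roots of these bounds are summable in $n$ when $q$ is large. Also $Y([b,b+r_0])\le R^{0.1}$, except on an event whose contribution decays faster than any power of $R$. Subadditivity and Minkowski's inequality give the bound for $[b,R]$. The left side is treated in the same way.
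\end{proof}

\section{One step of renormalization}\label{secstep}

\subsection{States and norms}

A \emph{state at scale} $R\in\cD$ is a pair $(v,\varphi)$. Here $v$ is an arbitrary potential on $(-R,R)$, and $\varphi$ is a real function of $\tau\cap I_{R/2}$ with $\varphi(\emptyset)=0$. A \emph{boundary condition} consists of an interval $H\supset I_R$ and an arbitrary potential outside $(-R,R)$. With suprema taken over boundary conditions, put
\begin{gather*}
|\varphi|_v:=\max\big(\sup|\langle\varphi\rangle_H|,\ R^{-10}\|\varphi\|_\infty\big),\\
\dist\big((v,\varphi),(v',\varphi')\big):=1\wedge\sup\big(|\log Z(H)-\log Z'(H)|+|\langle\varphi\rangle_H-\langle\varphi'\rangle'_H|\big).
\end{gather*}
Primes refer to the second state. A state is \emph{normalized} if $|\varphi|_v\le1$. With the convention $V_R=0$, we define three functions of the state:
\[
\chi:=\langle\varphi\rangle_{I_R},\qquad z:=X(I_R)/\sigma(R),\qquad W:=1+\big(Y(I_R)/\sigma(R)\big)^{100}.
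\]
We consider measurable functions $f(v,\varphi)$ that are linear in $\varphi$, and set
\[
\|f\|_0:=\sup\frac{|f|}{W},\qquad\|f\|_1:=\sup\frac{|f(v,\varphi)-f(v',\varphi')|}{(\dist+1/R)(W+W')},
\]
the suprema being over normalized states. Both norms of $\chi$ and of $\chi z$ are at most $C$.

Let $L=2M^3$, where $M$ is a power of two. Adding to $v$ a fresh random potential on $R\le|x|<LR$ produces a state at scale $LR$. This operation increases neither $|\varphi|_v$ nor distances. For a function $f$ at scale $LR$, let $Pf$ be its expectation over the fresh potential. It is a function at scale $R$.

\begin{proposition}\label{step}
There is an absolute choice of $L$, which may be taken as large as we like, such that the following holds for large $R$.
\begin{itemize}
\item[(i)] $\|P\chi-\chi\|_0+\|P(\chi z)-L^{-1/2}\chi z\|_0=o(1)$.
\item[(ii)] For each $f$ there are numbers $\alpha,s$ with $|\alpha|+|s|\le C\|f\|_0$ and
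\[
\|Pf-\chi(\alpha+sz)\|_0\le L^{-0.6}\|f\|_0+o(1)\|f\|_1 .
\]
\item[(iii)] $\|Pf\|_1\le C\|f\|_0+L^{-0.6}\|f\|_1$.
\end{itemize}
\end{proposition}

What matters is that the remainder in (ii) contracts faster than the factor $L^{-1/2}$ in (i).

\subsection{Screening by a good annulus}

\begin{lemma}\label{screen}
Let $k\ge C$ be a power of two, let $\lambda\ge1$, and let $r\in\cD$ be large. There is an event $\cG$, depending only on $(V_x)_{r\le|x|\le kr}$, with
\[
\bbP(\cG^c)\le C\lambda^3/k+Ce^{-c\lambda}+o(1),
\]
on which the following holds. For every $H\supset I_{kr}$ and every potential outside $I_{kr}$ there are numbers $\mathfrak a>0$ and $\mathfrak b\ge0$ such that
\begin{gather*}
Z(H)=(1+O(r^{-20}))\big(\mathfrak aZ(I_{2r})+\mathfrak b\big),\\
\langle\varphi\rangle_H=\frac{\mathfrak aZ(I_{2r})}{\mathfrak aZ(I_{2r})+\mathfrak b}\,\langle\varphi\rangle_{I_{2r}}+O(r^{-20}\|\varphi\|_\infty).
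\end{gather*}
This is valid for every potential on $(-r,r)$ with $Y(I_r)\le\lambda\sigma(r)$, and every function $\varphi$ of $\tau\cap(-r,r)$ with $\varphi(\emptyset)=0$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(r)$ and $\gamma:=8\lambda\sigma/(r\sqrt k)$. Put $S(t):=X(r,t)$ for $t\ge r$, $S(t):=-X(t,-r)$ for $t\le-r$, and $S:=0$ in between. Let $C_1$ be a large absolute constant. The event $\cG$ is defined by three conditions.
\begin{enumerate}
\item We have $|X(s,t)-S(t)+S(s)|\le\sigma$ when $s\le t$ both lie in $[r,kr]$ or both lie in $[-kr,-r]$. Also $|V_x|\le J\sigma$ for $r\le|x|\le kr$.
\item We have $|S|\le\lambda\sigma$ on $I_{3r}$, and $|S|\le\lambda\sqrt k\,\sigma$ on $I_{kr}$.
\item Either $S(t_1)\le-C_1\lambda\sigma$ for some $t_1\in[-kr/2,-3r]$, or $S(t_2)+\gamma t_2\le-C_1\lambda\sigma$ for some $t_2\in[3r,kr/2]$. The same holds for the function $t\mapsto-S(-t)$.
\end{enumerate}
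A Brownian motion with drift $\delta\ge0$ stays above $-a$ until time $T$ with probability at most $Ca(\delta+T^{-1/2})$. The two alternatives in (3) concern independent parts of the potential. So Proposition~\ref{brown}(c) gives the stated bound on $\bbP(\cG^c)$.

Call a Gibbs probability \emph{negligible} if it is at most $r^{-30}$. On $\cG$ we have $Y(I_{kr})\le C\lambda\sqrt k\,\sigma=o(r^\zeta)$. By \eqref{nojump}, a jump of length at least $r$ contained in $I_{kr}$ has negligible probability. It follows that
\begin{equation}\label{Sapprox}
|X(s,t)-S(t)+S(s)|\le C\lambda\sigma\qquad\text{for all }s\le t\text{ in }I_{kr}.
\end{equation}
Indeed, for an interval that meets $(-r,r)$, the lower bound follows by superadditivity. The upper bound follows by summing over a contact in $[-2r,-r]$ if $s<-r$, and over one in $[r,2r]$ if $t>r$.

We claim that under $\bP_H$ it is negligible that $\tau$ meets $(-r,r)$ but misses $[-3r,-2r]$. On this event there is a jump $(s,t)$ with $s<-3r$ and $-2r<t<r$, and we may assume that $s<-kr$. Let $(s',u)$ be the jump with $s'<kr/2\le u$.

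Suppose first that $u>kr$, and erase all contacts in $[t,s']$. The function $x^\zeta+y^\zeta-(x+y+w)^\zeta$ increases in $x$ and $y$. So the total cost of the jumps decreases by at least
\[
\big((k-2)^\zeta+(k/2)^\zeta-(2k)^\zeta\big)r^\zeta\ge cr^\zeta .
\]
The energy lost is at most $2Y(I_{kr})+C_*=o(r^\zeta)$. Summing over $t$ and $s'$ shows that this case is negligible.

Suppose next that $u\le kr$. Replace the part of $\tau$ between $s$ and $u$ by a jump $(s,t')$, with $|t'|\le kr/2$, followed by an arbitrary path from $t'$ to $u$. Put $g:=\zeta(t-s)^{\zeta-1}$. By concavity and \eqref{Sapprox}, the total weight is multiplied by at least
\[
\exp J\big(-g(t'-t)-S(t')-C\lambda\sigma\big).
\]
If $g\ge\gamma$, choose $t'=-kr/2$. If $g<\gamma$, choose $t'=t_1$ or $t'=t_2$ from condition (3). In every case the factor is at least $e^{J\sigma}$. Summing over $t$, $u$ and the three choices of $t'$ proves the claim. The mirror statement for $[2r,3r]$ is proved in the same way.

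Up to negligible events, the configurations therefore split into two classes. Those in the first class miss $(-r,r)$, and we let $\mathfrak b$ be their total weight. Those in the second have a first contact $a$ in $[-3r,-2r]$ and a last contact $b$ in $[2r,3r]$. Their total weight is a linear combination of the $Z(a,b)$, whose coefficients do not involve the potential on $(-r,r)$. Two applications of Lemma~\ref{couple}(i) give
\begin{equation}\label{factor}
Z(a,b)=(1+O(r^{-30}))\,\frac{Z(a,-r)}{Z(-2r,-r)}\,Z(I_{2r})\,\frac{Z(r,b)}{Z(r,2r)} .
\end{equation}
This defines $\mathfrak a$. Finally, Lemma~\ref{couple}(ii) replaces $\langle\varphi\rangle_{[a,b]}$ by $\langle\varphi\rangle_{I_{2r}}$.
\end{proof}

\subsection{A local limit theorem}

The next lemma is the only place where log-concavity of the disorder is used.

\begin{lemma}\label{llt}
Fix $\lambda$. Consider a normalized state at scale $R$ with $Y(I_R)\le\lambda\sigma(R)$, extended by a fresh potential. The following holds uniformly in the state, for $r\in\cD$ with $4R\le r\le LR$.
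\begin{itemize}
\item[(a)] With probability $1-o(1)$ we have $\langle\varphi\rangle_{I_r}=\chi+O(R^{-10})$ and
\[
X(I_r)=\sigma(R)z+X(-r,-R)+X(R,r)+o(\sigma(R)).
\]
\item[(b)] Let $\mathcal F_r$ be generated by the $V_x$ with $R\le|x|\le2R$ or $|x|\ge r$. There is an $\mathcal F_r$-measurable variable $\Xi$, not depending on the state, with the following property. With probability $1-o(1)$, the conditional law of $X(I_{2r})/\sigma(R)$ given $\mathcal F_r$ is within $o(1)$ in total variation of the Gaussian law with mean $z+\Xi$ and variance $2r/R-4$.
\end{itemize}
\end{lemma}

\begin{proof}
With probability $1-o(1)$ we have $Y(I_r)=o(R^\zeta)$. Then for fixed $\delta>0$, \eqref{nojump} bounds by $R^{-30}$ the Gibbs probability of a jump longer than $\delta R$. Lemma~\ref{couple}(ii) gives the first assertion in (a).

In the second assertion, the lower bound is superadditivity. For the upper bound, sum over the last contact $s\le-R$ and the first contact $t\ge R$, which we may take within $\delta R$ of $\mp R$. For $|x|<R$ we have $K(s,x)\le C_*K(-R,x)$ and $K(x,t)\le C_*K(x,R)$. Hence
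\[
X(I_r)\le\sigma(R)z+\max_sX(-r,s)+\max_t\big(V_t/J+X(t,r)\big)+C_*\log R .
\]
Now use Proposition~\ref{brown}(c) and let $\delta$ be small.

For (b), let $\sigma(R)\Xi$ be the sum of the values of $X$ on $[-2r,-r]$, $[-2R,-R]$, $[R,2R]$ and $[r,2r]$. The argument for (a), applied to $I_{2r}$, and Proposition~\ref{brown}(c) give the assertion in the sense of weak convergence.

To improve it, note that $X(I_{2r})$ is a convex function of the $\xi_x$ that are integrated out. Pr\'ekopa's theorem \cite{Pr} states that marginals of log-concave functions are log-concave. Applied to the epigraph of this function, it shows that the conditional distribution function is log-concave. If log-concave distribution functions converge to a Gaussian one, the derivatives of their logarithms converge almost everywhere, by concavity. So the densities of the absolutely continuous parts converge, and Scheff\'e's lemma gives convergence in total variation.
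\end{proof}

\subsection{Proof of Proposition \ref{step}}

In this proof the constants do not depend on $L$. Take $\lambda:=L^{1/100}$, and call a state \emph{typical} if $Y(I_R)\le\lambda\sigma(R)$. By subadditivity, the weight $\widetilde W$ of the extended state satisfies
\begin{equation}\label{weight}
\widetilde W\le C(L^{-50}W+U),
\end{equation}
where $U\ge1$ depends only on the fresh potential and has its $q$-th moment bounded by $C_q$ for each $q$. In particular $\|Pf\|_0\le C\|f\|_0$. An atypical state has $W\ge L$, and hence $\bbE\widetilde W\le CW/L$.

\medskip\noindent\emph{Proof of (i).}
For states with $Y(I_R)\le\lambda'\sigma(R)$, where $\lambda'$ is arbitrary but fixed, use Lemma~\ref{llt}(a) with $r=LR$. The fresh terms have mean $o(\sigma(R))$, and all the variables are uniformly integrable. For the other states, every term in (i) is at most $CW/\lambda'$.

\medskip\noindent\emph{Reduction to a function of one variable.}
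Let $r$ be either $r_1:=MR$ or $r_2:=M^2R$, and let $\cG_r$ be the event of Lemma~\ref{screen} with $kr=M^3R$. For $L$ large and then $\gep$ small,
\[
\bbP(\cG_{r_1}^c)\le C\lambda^3M^{-2},\qquad\bbP(\cG_{r_2}^c)\le C\lambda^3M^{-1}.
\]
Fix the potential outside $(-r,r)$ so that $\cG_r$ holds, and put $\varphi_0:=\ind\{\tau\cap(-r,r)\ne\emptyset\}$. Consider all potentials $u$ on $(-r,r)$ with $Y(I_r)\le\lambda\sigma(r)$. Since $\lambda\sigma(r)\le\sigma(LR)$, the resulting states at scale $LR$ have weight at most $U_r$. Here $U_r$ depends only on the potential outside $(-r,r)$, and has moments bounded like those of $U$.

Let $y_u$ be the value of $\log Z(I_{2r})$. By Lemma~\ref{screen},
\[
\dist((u,\varphi_0),(u',\varphi_0))\le2|y_u-y_{u'}|+Cr^{-20}.
\]
Define $\Theta(y)$ as the infimum of $f(u,\varphi_0)+4U_r\|f\|_1|y-y_u|$ over a countable dense set of such $u$, truncated at $\pm U_r\|f\|_0$. Then
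\[
|\Theta|\le U_r\|f\|_0,\qquad\operatorname{Lip}\Theta\le4U_r\|f\|_1,\qquad|f(u,\varphi_0)-\Theta(y_u)|\le\frac{CU_r\|f\|_1}{LR}.
\]
Let $\mathcal U_r$ be the event that
\[
Y([-r,-R])+Y([R,r])+(|V_R|+|V_r|)/J\le\lambda\sigma(r)/2 .
\]
Its complement has probability at most $Ce^{-c\lambda}$. On $\cG_r\cap\mathcal U_r$, a typical state $(v,\varphi)$ extends to one of the potentials $u$ above. Moreover $\langle\varphi\rangle_{I_{2r}}=\chi+O(R^{-10})$, by \eqref{nojump} and Lemma~\ref{couple}(ii). By Lemma~\ref{screen}, $(u,\varphi)$ is within distance $CR^{-10}$ of $(u,\chi\varphi_0)$. As $f$ is linear in $\varphi$, we conclude that on $\cG_r\cap\mathcal U_r$
\begin{equation}\label{scalar}
f(u,\varphi)=\chi\,\Theta(\log Z(I_{2r}))+O\big(U_r\|f\|_1/(LR)\big).
\end{equation}

\medskip\noindent\emph{Proof of (ii).}
Consider a typical state. Split the expectation according to the events $\cG_{r_2}$, $\cG_{r_1}\setminus\cG_{r_2}$ and the rest. By H\"older's inequality the rest contributes at most $C(\lambda^3M^{-2})^{0.99}\|f\|_0$.

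Let $\mathcal B$ be one of the first two events, and let $r$ be $r_2$ or $r_1$ accordingly. Then $\mathcal B\in\mathcal F_r$. By \eqref{scalar} and Lemma~\ref{llt}(b), the contribution of $\mathcal B$ is
\[
\chi\,\overline\Theta(z)+O\big(e^{-c\lambda}+o(1)\big)\|f\|_0+o(1)\|f\|_1,
\]
where, with $\mathcal N$ an independent standard Gaussian variable,
\[
\overline\Theta(z):=\bbE\Big[\ind_{\mathcal B}\,\Theta\Big(J\sigma(R)\big(z+\Xi+\sqrt{2r/R-4}\,\mathcal N\big)\Big)\Big].
\]
The function $\overline\Theta$ does not depend on the state. For $i=0,1,2$, its $i$-th derivative is bounded by $C(R/r)^{i/2}\bbP(\mathcal B)^{0.99}\|f\|_0$. Let $\alpha+sz$ be the sum of the first-order Taylor polynomials at $0$ of the two functions $\overline\Theta$. Since $z^2\le W$, the total error is at most $o(1)\|f\|_1$ plus
\[
C\big(M^{-2}+M^{-1}(\lambda^3M^{-1})^{0.99}+(\lambda^3M^{-2})^{0.99}\big)W\|f\|_0\le CL^{-0.63}W\|f\|_0 .
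\]
For an atypical state, both $|Pf|$ and $|\chi(\alpha+sz)|$ are at most $CL^{-0.99}W\|f\|_0$. This proves (ii) when $L$ is large enough.

\medskip\noindent\emph{Proof of (iii).}
Take two normalized states at distance $\delta$. We may assume $\delta<1$, and we extend both by the same fresh potential. If one of them is atypical, \eqref{weight} gives (iii) with $C/L$ in front of $\|f\|_1$.

Otherwise take $r=r_1$. The complement of $\cG_r\cap\mathcal U_r$ contributes at most $CL^{-0.63}\|f\|_1(\delta+1/R)$. On $\cG_r\cap\mathcal U_r$ we use \eqref{scalar} and $|\chi-\chi'|\le\delta$. The factorization \eqref{factor}, applied with $R$ in place of $r$, gives
\[
\log Z'(I_{2r})=\log Z(I_{2r})+t+O(R^{-20}),\qquad t:=\log\frac{Z'(I_{2R})}{Z(I_{2R})} .
\]
The variable $t$ is $\mathcal F_r$-measurable and $|t|\le\delta$. Writing $y=\log Z(I_{2r})$, it remains to bound
\[
\bbE\big[\ind_{\cG_r\cap\mathcal U_r}(\Theta(y+t)-\Theta(y))\big].
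\]
Removing $\mathcal U_r$ costs $Ce^{-c\lambda}\|f\|_1\delta$. By Lemma~\ref{llt}(b), replacing the conditional law of $y$ by a Gaussian law costs $o(1)\|f\|_1\delta$. This Gaussian law has variance at least one, so what is left is at most $C\|f\|_0\delta$. \qed

\medskip
From now on $L$ is fixed, and constants may depend on it.

\section{Decay of the response to local perturbations}\label{secirr}

\subsection{Responses}

Fix a number of intervals and a constant $\varkappa$; the constants $C_*$ may now depend on both. Let $H_1,H_2,\dots$ be these intervals, with endpoints in $m\bbZ\cap[0,\varkappa N]$. Let each $g_i$ be a function of the vector $(X(H_l)/N^\zeta)_l$ that is bounded by $1$ and $1$-Lipschitz. The \emph{response} of a quantity $O(H)$ is
\[
\cR[O]:=\frac1N\sum_i\bbE\big[g_i\,O(H_i)\big].
\]
We say that $(g_i)$ is \emph{tuned} if $\cR[\partial_hX]=0$.

Let $R_0\in\cD$ be large, let $R_j:=L^jR_0$, and let $n$ be the last index with $R_n\le\gep^4N$. For a state at scale $R_j$, let $\varphi_x$ be the translate of $\varphi$ by $x$, and put
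\[
G_j(v,\varphi):=\frac1N\sum_i\sum_x\bbE\big[g_i\langle\varphi_x\rangle_{H_i}\ \big|\ V_{x+\cdot}=v\text{ on }(-R_j,R_j)\big].
\]
The inner sum is over the $x\in m\bbZ\cap H_i$ that are at distance at least $R_j$ from the endpoints of all the $H_l$. Counting the omitted $x$, we get for both norms
\begin{equation}\label{source}
\|G_n\|\le C_*,\qquad\|G_j-PG_{j+1}\|\le C_*R_j/N .
\end{equation}
Now let $\varphi$ also depend on the potential on $(-R_j,R_j)$, and put $\Sigma\varphi(H):=\sum_{x\in m\bbZ}\langle\varphi_x\rangle_H$. The same counting gives
\begin{equation}\label{bulk}
\cR[\Sigma\varphi]=\bbE G_j(V,\varphi)+O\big(C_*R_jN^{-1}\,\bbE\|\varphi\|_\infty\big).
\end{equation}
We call the last term the \emph{boundary term}.

\begin{proposition}\label{irr}
If $(g_i)$ is tuned, then $\|G_j\|_0\le C_*R_j^{0.6}N^{-1/2-23\gep}$ for all $j\le n$.
\end{proposition}

The rest of the section is devoted to the proof.

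\subsection{Reduction to a single sequence}

We write $G_j=\chi(\alpha_j+s_jz)+F_j$, starting from $\alpha_n=s_n=0$. Let $\alpha,s$ be the numbers that Proposition~\ref{step}(ii) associates with $F_{j+1}$, and set
\[
\alpha_j:=\alpha_{j+1}+\alpha,\qquad s_j:=L^{-1/2}s_{j+1}+s.
\]
Proposition~\ref{step} and \eqref{source} give
\begin{align*}
\|F_j\|_0&\le L^{-0.6}\|F_{j+1}\|_0+o(1)\big(|\alpha_{j+1}|+|s_{j+1}|+\|F_{j+1}\|_1\big)+C_*R_j/N,\\
\|F_j\|_1&\le L^{-0.6}\|F_{j+1}\|_1+C\big(|\alpha_{j+1}|+|s_{j+1}|+\|F_{j+1}\|_0\big)+C_*R_j/N .
\end{align*}
Let $\delta$ be the square root of the $o(1)$ in the first line, and put
\[
\rho_j:=C\big(\|F_j\|_0+\delta\|F_j\|_1\big)+C_*(R_j/N)^{0.6}.
\]
If the two constants in this definition are large enough, then
\begin{equation}\label{rec}
\begin{gathered}
|\alpha_j-\alpha_{j+1}|+|s_j-L^{-1/2}s_{j+1}|\le\rho_{j+1}/L,\\
\rho_j\le L^{-0.55}\rho_{j+1}+o(1)\big(|\alpha_{j+1}|+|s_{j+1}|\big).
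\end{gathered}
\end{equation}
By monotonicity, $|\ind_{E_{a,b}}|_v=\max(\chi,R_j^{-10})$ when $[a,b]\subset I_{R_j/2}$. Therefore
\begin{equation}\label{mark}
G_j(v,\ind_{E_{a,b}})=\chi(\alpha_j+s_jz)+O\big(\rho_jW(\chi+R_j^{-10})\big).
\end{equation}

We now use the tuning to show that
\begin{equation}\label{alpha}
|\alpha_j|\le C(|s_j|+\rho_j)\qquad\text{for all }j .
\end{equation}
For a fixed $Q_0\ge2$, \eqref{rec} shows that the inequality $|\alpha|\ge Q_0(|s|+\rho)$ passes from $j+1$ to $j$. It is thus enough to exclude it at $j=0$.

For $1\le x\le m$, put $\pi_x:=\bbE\bP_{I_{R_0}}(x\in\tau)$. By \eqref{double} we have $\pi_x\ge R_0^{-1}$. Lemma~\ref{palm}, \eqref{bulk} and \eqref{mark} give
\[
0=J\cR[\partial_hX]=\big(\alpha_0+O(|s_0|+\rho_0)\big)\sum_{x=1}^m\pi_x+O(C_*/N).
\]
Since $\rho_0\ge N^{-0.6}$, this proves \eqref{alpha} for large $N$.

Let $\delta'=o(1)$ tend to zero sufficiently slowly, and let $j^*$ be the largest $j$ with $\rho_j\le\delta'|s_j|$. If there is none, put $j^*=-1$. By \eqref{rec} and \eqref{alpha}, we have $\rho_{j-1}\le L^{-0.54}\rho_j$ for $j>j^*$. Hence
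\begin{equation}\label{fast}
|\alpha_j|+|s_j|+\rho_j\le C_*(R_j/N)^{0.54}\qquad\text{for }j\ge\max(j^*,0) .
\end{equation}
If $j^*\le C_*$, the proposition follows at once. Otherwise, note that the inequality $\rho\le\delta'|s|$ also passes from $j+1$ to $j$. After changing the sign of all the $g_i$ if necessary, we have for $j\le j^*$
\begin{equation}\label{cone}
s_j>0,\qquad\rho_j=o(s_j),\qquad|\alpha_j|\le Cs_j,\qquad s_{j-1}=(L^{-1/2}+o(1))s_j .
\end{equation}
In particular $\|G_j\|_0\le CR_j^{0.6}s_0$ for $j\le j^*$. It remains to prove that
\begin{equation}\label{goal}
s_0\le C_*N^{-1/2-23\gep}.
\end{equation}

\subsection{An exact identity}

Let $R\in\cD$. If $\tau$ meets $(0,R]$, let $a$ and $b$ be its first and last contact there, and put
\[
\varphi^R:=V_a/J+X(a,b).
\]
Otherwise put $\varphi^R:=0$. The energy collected in windows of length $R$ is
\[
\mathcal E_R(H):=\frac mR\,\Sigma\varphi^R(H).
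\]
Here the potential at the left endpoint of $H$ is counted as zero, so that $\mathcal E_R(H)\to X(H)$ as $R\to\infty$.

Compare a window of length $2R$ with its two halves. If at most one half is visited, the values agree. Otherwise let $a,b$ be the first and last contact in the window, and let $(u,w)$ be the jump between the halves. The value on the window minus the values on the halves is then
\[
J^{-1}\big(\log K(u,w)-\log\bP_{[a,b]}(E_{u,w})\big).
\]
Given $a$ and $b$, the mean of $-\log\bP_{[a,b]}(E_{u,w})$ is the entropy of $(u,w)$, which lies in $[0,2\log R]$. Averaging over the position of the window, we get
\begin{equation}\label{euler}
\mathcal E_{2R}(H)-\mathcal E_R(H)=-\sum_{e}w_R(e)\,\ell(e)^\zeta\,\bP_H(E_e)+\frac m{2R}\,\Sigma\eta^R(H).
\end{equation}
The sum is over pairs $e=(u,w)$ with $u<w$, of length $\ell(e):=w-u$, and
\[
w_R(e):=\frac m{2R}\,\#\{x\in m\bbZ:x-R<u\le x<w\le x+R\}.
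\]
The function $\eta^R$ depends on the contacts and the potential in $(0,2R]$. It vanishes unless both halves are visited, and $\|\eta^R\|_\infty\le C_*\log(2R)$.

Put $U_j:=\cR[\mathcal E_{R_j/2}]$. For the state $(V,\varphi^{R_j/2})$ at scale $R_j$, Proposition~\ref{brown} and \eqref{nojump} give
\[
\chi/\sigma(R_j)=B_{1/2}-B_0+o(1),\qquad z=B_1-B_{-1}+o(1)
\]
in $L^2$. Hence \eqref{bulk} and \eqref{cone} yield
\begin{equation}\label{U}
U_j=(1+o(1))\,m\,\frac{\sigma(R_j)}{R_j}\,s_j\qquad\text{for }j\le j^* .
\end{equation}
In particular $U_j>0$ and $U_{j+1}=(1+o(1))U_j$. We shall use \eqref{euler} to show that $U_j$ grows.

\subsection{The effect of a long jump}

Let $e=(a,b)$ with $0\le a<m$ have large length $\ell$. Let $Q$ be a large absolute constant, and let $k=k(e)$ be the first index with $\sigma(R_k)\ge\ell^\zeta/Q$. By Proposition~\ref{brown}(a),
\begin{equation}\label{kl}
\ell/R_k=o(1),\qquad R_k\le C_*\ell,\qquad cQ\le\ell^\zeta/\sigma(R_k)\le Q .
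\end{equation}

\begin{lemma}\label{sign}
If $k\le j^*$, then
\[
\bbE G_k(V,\ind_{E_e})\le-s_k\,\bbE\bP_{I_{R_k}}(E_e)+Cs_kR_k^{-10}.
\]
\end{lemma}

\begin{proof}
Write $R=R_k$ and $\chi=\bP_{I_R}(E_e)$. Up to an error $CR^{-10}s_k$ in \eqref{mark}, we may restrict to the event that $\chi\ge R^{-20}$ and $\max_{I_R}|V|\le R^{0.1}$. We have the identity
\[
X(I_R)=X(-R,a)+X(b,R)+J^{-1}\big(\log K(a,b)+V_b-\log\chi\big).
\]
With $T:=(Y([-R,a])+Y([b,R]))/\sigma(R)$, it gives $z\le-cQ+T+1$.

Since $\bP_{[a,b]}(E_e)\ge\chi$, we also have $X(a,b)\le0$. So \eqref{low} and \eqref{inside} give $Y([a,b])\le3\ell^\zeta$, and therefore $W\le C(Q+T)^{100}$. By Lemma~\ref{palm}, \eqref{mark} and \eqref{cone},
\[
\bbE G_k(V,\ind_{E_e})\le s_k\big(C-cQ+o(1)Q^{100}\big)\bbE\chi+Cs_kR^{-10}.
\]
Choose first $Q$ large and then $\gep$ small.
\end{proof}

Say that $e$ has \emph{level} $j$ if $R_j/4<\ell(e)\le R_{j+1}/4$. Let $r(e)$ be the smallest element of $\cD$ that is at least $\ell(e)$, and put
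\[
p(e):=\bbE f_{r(e)}(e),\qquad P_j:=\frac1m\sum_{e}\ell(e)\,p(e),
\]
where the sum is over the $e$ of level $j$ with left endpoint in $[0,m)$.

\begin{lemma}\label{growth}
Let $B:=10\cdot4^{23}$. For $C_*\le j\le j^*-C_*$,
\[
U_{j+1}\ge U_j\,(1+BP_j-\delta_j),\qquad\delta_j:=C_*\big(R_j^{-0.4}+(R_j/N)^{0.4}\big).
\]
\end{lemma}

\begin{proof}
Take responses in \eqref{euler} and sum over $R\in\cD$ with $R_j/2\le R<R_{j+1}/2$. We evaluate the terms $\eta^R$ with $G_{j+1}$. We group the jumps into classes modulo $m\bbZ$, and evaluate the class of $e$ with $G_{k(e)}$ if $\ell(e)$ is large. The finitely many shorter classes are evaluated at a fixed scale. Note that $w_R(e)\le m\ell(e)/R$, and that $w_R(e)=0$ for $\ell(e)\ge2R$.

There are three kinds of error.
\begin{itemize}
\item The terms $\eta^R$ contribute $O(C_*s_j\log R_j/R_j)$.
\item The short classes and the error terms in Lemma~\ref{sign} contribute $O(C_*s_0/R_j)$, because $s_k\le R_k^{0.6}s_0$.
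\item The boundary terms contribute $O(C_*R_j^\zeta/N)$. Indeed, by \eqref{kl} they only involve jumps lying within $C_*R_j$ of an endpoint, and the total length of such jumps in a configuration is at most $C_*R_j$.
\end{itemize}
We have $s_j\ge s_0$ and $s_j\ge(R_j/N)^{0.6}$. By \eqref{U}, the three errors add up to at most $\delta_jU_j$.

By Lemma~\ref{sign}, all the remaining terms are nonnegative. We keep only those where $e$ has level $j$ and $R=r(e)$, for which $w_R(e)\ge1/5$. For such $e$ we have $\ell^\zeta\ge\sigma(R_j)$, and \eqref{cone} and \eqref{double} give
\[
s_k\ge c\,(R_k/\ell)^{0.49}s_j,\qquad\bbE\bP_{I_{R_k}}(E_e)\ge c\,(R_k/\ell)^{-0.01}p(e).
\]
So these terms add up to at least $c\min_e(R_k/\ell)^{0.48}P_jU_j$. By \eqref{kl}, this exceeds $BP_jU_j$ when $\gep$ is small.
\end{proof}

\subsection{End of the proof of Proposition \ref{irr}}

Recall that $\pi(R)=\bbE\bP_{I_R}(0\in\tau)$. By \eqref{ccfs} and Proposition~\ref{brown}(b),
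\begin{equation}\label{pidecay}
\pi(R_j)\le C_*R_j^{-\gep}.
\end{equation}
We show that this decay forces jumps to be frequent. Let $j<j'$. Condition on the outermost contacts in $I_{R_j}$, and use monotonicity and then Harris's inequality. This gives
\[
\pi(R_{j'})\ge\pi(R_j)\ \bbE\bP_{I_{R_{j'}}}\big(\tau\text{ meets }[-R_j,0]\text{ and }[0,R_j]\big).
\]
If the last event fails, then $0$ is covered by a jump of level at least $j$. By monotonicity, the jumps of level $i<j'$ contribute at most $2P_i$. Longer jumps have probability $o(1)$ by \eqref{nojump}. Hence
\begin{equation}\label{window}
\pi(R_{j'})\ge\Big(1-2\sum_{j\le i<j'}P_i-o(1)\Big)\pi(R_j).
\end{equation}

Shrink the range of levels in Lemma~\ref{growth} by $C_*$ at each end, so that $\sum\delta_j\le1/2$ on it. Split this range into consecutive groups, closing a group as soon as the sum of its $P_i$ reaches $1/10$. Across any group, including the last incomplete one, $\pi$ drops by a factor at most $4$. This follows from \eqref{double} for the last level of the group and from \eqref{window} for the others.

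By \eqref{pidecay} there are thus at least $\gep\log_4R_{j^*}-C_*$ complete groups. Over each of them, $\prod(1+BP_i)\ge B/10=4^{23}$. Lemma~\ref{growth} gives
\[
U_{j^*}\ge c_*R_{j^*}^{23\gep}\,U_0 .
\]
Combining this with \eqref{U} and \eqref{fast}, we obtain
\[
s_0\le C_*R_{j^*}^{-1/2-23\gep}(R_{j^*}/N)^{0.54}\le C_*N^{-1/2-23\gep}.
\]
This is \eqref{goal}. \qed

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

We now fix $\gep$ small enough for the preceding results. They hold for every $\Gamma$, so the resulting $\zeta_0$ is absolute. From here on, asymptotic notation has its usual meaning as the lengths tend to infinity.

\subsection{Comparison of two models}

\begin{proposition}\label{compare}
Consider two models of period one, the second denoted by primes, and fix $m\in\bbN$ and $\varkappa\ge1$. Let $\Phi$ be a function of finitely many variables with bounded first and second derivatives. Then, uniformly over intervals $H_l\subset[0,\varkappa N]$ with integer endpoints,
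\[
\bbE\,\Phi\Big(\Big(\frac{X(mH_l)}{(mN)^\zeta}\Big)_l\Big)\Big|_{h=h_{mN}}=\bbE\,\Phi\Big(\Big(\frac{X'(H_l)}{N^\zeta}\Big)_l\Big)\Big|_{h=h'_N}+O(N^{-20\gep}).
\]
\end{proposition}

\begin{proof}
We use two kinds of paths of models, indexed by $\theta\in[0,1]$.

A path of the first kind joins any two models of period one. Its kernel is $K^{1-\theta}K'^{\,\theta}$, and its potential is $h+(1-\theta)\Psi(\xi_x)+\theta\Psi'(\xi'_x)$ with $\xi$ and $\xi'$ independent.

The path of the second kind has period $m$, $J=1$, and potential $V_x=h+\omega_x$ with $\omega_x$ standard Gaussian. Its kernel is
\[
K_\theta(a,b):=\exp\big(-(1+x_b-x_a)^\zeta\big),\qquad x_a:=(1-\theta)a+\theta m\lceil a/m\rceil .
\]
Along both paths \eqref{monge} holds, and $\Gamma$ can be chosen independent of $\theta$. Also $\kappa(e):=\partial_\theta\log K_\theta(e)+\ell(e)^\zeta\partial_\theta J$ is bounded.

\medskip\noindent\emph{The derivative along a path.}
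Assume that $N$ and the endpoints of the $H_l$ are multiples of the period. We claim that, with $h=h_N(\theta)$,
\begin{equation}\label{deriv}
\frac{d}{d\theta}\,\bbE\,\Phi\big((X(H_l)/N^\zeta)_l\big)=O(N^{-20\gep}).
\end{equation}
Put $g_l:=\partial_l\Phi((X(H_i)/N^\zeta)_i)$, and add the interval $H_0:=[0,N]$ with a constant $g_0$. This does not change the derivative, because $\bbE X(H_0)=N^\zeta$ along the path. Choose $g_0$ so that $\cR[\partial_hX]=0$. By \eqref{tbounds}, $g_0=O(N^{2\gep})$. The derivative in \eqref{deriv} then equals $N^{1-\zeta}\cR[\partial_\theta X]$, where
\[
\partial_\theta X(H)=\frac1J\Big\langle\sum_{\text{contacts }x}\partial_\theta V_x+\sum_{\text{jumps }e}\kappa(e)\Big\rangle_H-\frac{\partial_\theta J}J\Big(X(H)+\Big\langle\sum_{\text{jumps }e}\ell(e)^\zeta\Big\rangle_H\Big).
\]
The first sum omits the left endpoint of $H$. In the response we may replace $\partial_\theta V_x$ by its conditional expectation given $V_x$.

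We have $\sum_{R\in\cD}w_R(e)=1$, unless $e$ lies in a single cell $(im,(i+1)m]$, in which case the sum is zero. When \eqref{euler} is summed over $R$, the costs of the jumps between cells therefore cancel in the last bracket. We distribute the terms $\kappa(e)$ over the scales with the same weights $w_R(e)$. The result is
\[
\partial_\theta X=\Sigma\varphi+\sum_{R\in\cD}\frac m{2R}\,\Sigma\widetilde\eta^R .
\]
Here $\varphi$ depends on one cell and $\|\varphi\|_\infty$ has a bounded second moment, while $\widetilde\eta^R$ has the same properties as $\eta^R$. The terms with $R>R_n/4$ add up to $O(\log N)$.

Apply \eqref{bulk} and Proposition~\ref{irr} to the $g_l$ divided by $C_*N^{2\gep}$. We get
\[
|\cR[\partial_\theta X]|\le C_*N^{2\gep}\Big(\frac{\log^2N}N+\sum_j\frac{\log R_j}{R_j}\,R_j^{0.6}N^{-1/2-23\gep}\Big)\le C_*N^{-1/2-21\gep}.
\]
This proves \eqref{deriv}.

\medskip\noindent\emph{Decimation.}
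A path of the first kind, used at length $mN$, joins the first model to the start of the second path. At the end of the second path, all the sites of the cell $((i-1)m,im]$ have the same position $x_a=im$. Sum over the nonempty sets $S$ of contacts in each cell. This gives a model of period one, with kernel $\exp(-(1+mn)^\zeta)$, constant $J''=m^\zeta$, and potential
\[
V''_i=\log\sum_{S\neq\emptyset}\exp\Big(1-|S|+\sum_{x\in S}V_x\Big).
\]
This potential is a convex function of a Gaussian vector. We take $V_x$ at the value $h=h_{mN}(1)$, which is bounded, so the new model satisfies our conditions with a constant $\Gamma$ independent of $N$. The potential $V''$ corresponds to the value $0$ of its parameter $h$.

The partition functions $Z(ma,mb)$ and $Z''(a,b)$ differ only because the site $mb$ is forced to be a contact in the former. Their logarithms thus differ by $O(1)$ in $L^1$. In particular $\bbE X''(0,N)=N^\zeta+O(1)$, and \eqref{tbounds} gives $h''_N=O(N^{-2\zeta})$. Moving the parameter from $0$ to $h''_N$ changes each $X''(H_l)$ by $O(N^{2\gep})$, which is negligible. A last path of the first kind, used at length $N$, leads to the second model.
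\end{proof}

We shall also need an elementary fact.

\begin{lemma}\label{seq}
Let $\kappa>0$. Suppose that for each $m\in\bbN$ we have $a_{mN}=a_N+c_m+O(N^{-\kappa})$, with a constant that may depend on $m$. Then $c_{mm'}=c_m+c_{m'}$, and $a_N=a+c_N+O(N^{-\kappa})$ for some $a$.
\end{lemma}

\begin{proof}
The limit $b_N:=\lim_k(a_{2^kN}-kc_2)$ exists and equals $a_N+O(N^{-\kappa})$. It satisfies $b_{mN}=b_N+c_m$ exactly, so that $b_N=b_1+c_N$.
\end{proof}

\subsection{The width of the critical window}

Consider a model of period one, and put
\[
e_n(h):=\bbE X(0,n),\qquad t_n:=\partial_he_n(h_c),\qquad u_N:=h_N-h_c,\qquad\Delta_N:=h_N-h_{2N}.
\]
By convexity and \eqref{low}, $t_Nu_N\le3N^\zeta$ for large $N$. Also $e_{2N}(h_N)\ge2N^\zeta$ and $\partial_he_{2N}\le2N/J$. With \eqref{tbounds}, these bounds give
\[
c_*N^{\zeta-1}\le\Delta_N\le u_N\le C_*N^{-\zeta}.
\]

Take $n\asymp N^{1-10\gep}$. Lemma~\ref{infl} bounds $\partial_h^2e_n$ by $C_*n^{3/2}$, and $n^{3/2}u_N/t_n=O(N^{-2\gep})$. Hence
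\[
e_n(h_N)-e_n(h_{2N})=t_n\Delta_N\big(1+O(N^{-2\gep})\big),\qquad t_n\Delta_N\ge c_*N^{\zeta-12\gep}.
\]
Apply Proposition~\ref{compare} with $\Phi$ linear, at the lengths $N$ and $2N$. For any two models of period one and any fixed $m$, we find
\begin{equation}\label{key}
t_{mn}\Delta_{mN}=m^\zeta\,t'_n\Delta'_N\big(1+O(N^{-2\gep})\big).
\end{equation}

First let the two models be equal. For $N\le N'\le2N$ we may use the same $n$ in \eqref{key}. So the ratios $\Delta_{mN}/\Delta_N$ and $\Delta_{mN'}/\Delta_{N'}$ agree up to a factor $1+O(N^{-2\gep})$. Thus $\log(\Delta_{mN}/\Delta_N)=c_m+O(N^{-2\gep})$ for some $c_m$. By Lemma~\ref{seq},
\[
\Delta_N=e^{a+c_N}\big(1+O(N^{-2\gep})\big).
\]
Since $u_N=\sum_{k\ge0}\Delta_{2^kN}$ is finite, $c_2<0$, and $u_N$ has the same form with another constant $a$.

If $N$ is large and $N'\ge6N$, superadditivity and \eqref{low} give
\[
e_{N'}(h_N)\ge(N'/N-3)N^\zeta\ge N'^{\,\zeta}.
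\]
Hence $u_{N'}\le u_N$, and $c_{N'}\le c_N+O(1)$. Applied to powers of two arbitrary integers, this shows that $c_m/\log m$ does not depend on $m$. Writing $c_m=-y\log m$, we have proved that
\begin{equation}\label{uN}
u_N\sim C_1N^{-y},\qquad C_1\in(0,\infty).
\end{equation}
Now \eqref{key} gives $t_{mn}=m^{\zeta+y}t_n(1+O(n^{-2\gep}))$. By Lemma~\ref{seq} again,
\begin{equation}\label{tN}
t_n\sim C_2n^{\zeta+y},\qquad C_2\in(0,\infty).
\end{equation}

Finally, use \eqref{key} with $m=1$ and two different models. Comparing powers of $N$ gives
\[
(1-10\gep)(\zeta+y)-y=(1-10\gep)(\zeta+y')-y',
\]
that is, $y=y'$. So $y$ depends on $\zeta$ only, and \eqref{tbounds} shows that $\zeta\le y\le1/2$. We set
\[
\nu(\zeta):=(1-\zeta)/y .
\]

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $k\in\bbN$. By Proposition~\ref{compare}, the sequence $e_{kN}(h_N)/N^\zeta$ satisfies the hypothesis of Lemma~\ref{seq} with $c_m=0$. It therefore converges. By \eqref{finvol},
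\[
\Big|J^{-1}N^{1-\zeta}\tf(h_N)-\frac{e_{kN}(h_N)}{kN^\zeta}\Big|\le C_*k^{\zeta-1}.
\]
As $k$ is arbitrary, $N^{1-\zeta}\tf(h_N)$ converges to a finite limit. This limit is at least $J$, by \eqref{finvol} and the definition of $h_N$. Together with \eqref{uN}, this gives the theorem along the sequence $u=u_N$. The general case follows because $\tf$ is monotone and $u_{N+1}/u_N\to1$. The bounds on $\nu$ follow from those on $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The mean number of contacts at the critical point is $Jt_N$. The statement is thus \eqref{tN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix finitely many pairs $s_l<t_l$, and put $H_l^N:=[\lfloor Ns_l\rfloor,\lfloor Nt_l\rfloor]$. For $\Phi$ as in Proposition~\ref{compare} and $k\in\bbN$, let
\[
q_N(k):=\bbE\,\Phi\big((X(H^N_l)/N^\zeta)_l\big)\Big|_{h=h_{kN}} .
\]
The endpoints of $mH_l^N$ and $H_l^{mN}$ differ by at most $m$. By \eqref{add}, the corresponding values of $X$ differ by $O(\log N)$ in $L^1$. Proposition~\ref{compare} and Lemma~\ref{seq} then show that $q_N(k)$ converges, and that its limit does not depend on the model.

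It remains to replace $h_{kN}$ by $h_c$. The field $X$ increases with $h$. For $n\asymp N$ and $k$ large, convexity and \eqref{uN} give
\[
0\le e_n(h_{kN})-e_n(h_c)\le\frac{u_{kN}}{u_n}\,\big(e_n(h_n)-e_n(h_c)\big)=O(k^{-y}N^\zeta),
\]
with a constant independent of $k$ once $N$ is large. Letting $k\to\infty$, we see that the expectations at $h_c$ converge to a limit that does not depend on the model.

Proposition~\ref{brown}(b) gives tightness and the convergence of moments. Stationarity, self-similarity and independence on non-overlapping intervals pass to the limit. Finally, $\cX(0,1)\ge-1$ by \eqref{low}, and $\Var\cX(0,1)\ge c\gep^2$ by Proposition~\ref{brown}(a).
\end{proof}

\end{document}
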